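\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{vprime}{Visual primeness}
\newtheorem*{counter}{Fibered counterexamples}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[State surfaces, veering of chords, and primeness of links]
{State surfaces, veering of chords, and visual primeness of homogeneous and semi-adequate links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a link diagram is visually prime if it is adequate and homogeneous with respect to some Kauffman state. For the Seifert state, this establishes Cromwell's conjecture for all homogeneous diagrams and extends the theorem of Feller, Lewark, and Orbegozo Rodriguez on alternative diagrams. For the all-$A$ state, it shows that connected prime semi-adequate diagrams represent prime links, which solves a problem posed by Ozawa and by Futer, Kalfagianni, and Purcell.

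The proof compares the chords that a decomposition sphere cuts out of the two disks above and below a state circle. It requires neither orientability of the state surface nor any earlier visual primeness result.

Without homogeneity, Cromwell's conjecture is false by an example of Stoimenow. We show that it fails even for fibered knots and for diagrams on which every Reidemeister move adds crossings.
\end{abstract}

\maketitle

\section{Introduction}

We study connected sum decompositions of links in $S^3$ by means of the state surfaces of their diagrams. A diagram is \emph{visually prime} if either its link is prime, or the link is exhibited as a non-trivial connected sum by a circle that meets the diagram in two points. Two families of diagrams have long been expected to have this property: the homogeneous diagrams of Cromwell~\cite{Cro89} and the semi-adequate diagrams of Lickorish and Thistlethwaite~\cite{LT}. In this paper we confirm both expectations with a single argument. All diagrams are assumed to be connected, since a split diagram may be treated one component at a time.

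\subsubsection*{Visual primeness}
The subject begins with Menasco's theorem on alternating diagrams~\cite{Men}. Cromwell~\cite{Cro93} treated positive braids, and conjectured visual primeness whenever Seifert's algorithm produces a surface of minimal genus, as it does for homogeneous diagrams. Positive diagrams were handled by Ozawa~\cite{Oza02}. Feller, Lewark, and Orbegozo Rodriguez settled the case of homogeneous braids~\cite{FLOR24}, and then that of Kauffman's alternative diagrams~\cite[Theorem~6.2]{FLOR25}, which contains all the cases just listed.

In a different direction, Ozawa~\cite{Oza11} considered the diagrams that are adequate and homogeneous with respect to an arbitrary state, now called \emph{homogeneously adequate}. He asked how to determine primeness from such a diagram \cite[Section~5, Problem~2]{Oza11}. For semi-adequate diagrams, visual primeness is Problem~10.6 of Futer, Kalfagianni, and Purcell~\cite{FKP13}. They record it as a conjecture in~\cite{FKP15}, and prove it there under an additional hypothesis on the cycles of length two in the state graph. Our main result needs no additional hypothesis.

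\begin{vprime}[Theorem~\ref{thm:main}]
Every homogeneously adequate diagram is visually prime. In particular, so is every homogeneous diagram and every semi-adequate diagram.
\end{vprime}

It follows that the prime factors of a non-split homogeneous, semi-adequate, or adequate link are again of the same kind; see Corollary~\ref{cor:factors}.

\subsubsection*{Cromwell's conjecture beyond homogeneity}
One cannot hope for Cromwell's conjecture in full: Stoimenow~\cite[Figure~15]{Sto} found a prime diagram of genus two for the sum of $5_2$ and its mirror image. It is natural to try to save the conjecture by restricting to fibered knots, or to diagrams that cannot be simplified. Neither restriction helps.

\begin{counter}[Proposition~\ref{prop:counter}]
There are infinitely many composite fibered knots with a prime diagram for which Seifert's algorithm yields the fiber surface, and on which every Reidemeister move increases the number of crossings.
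\end{counter}

Moreover, a single crossing that violates homogeneity is enough to make the conclusion of Theorem~\ref{thm:main} fail; see Remark~\ref{rem:sharp}.

\subsubsection*{Veering of chords}
A state surface is an iterated Murasugi sum of checkerboard surfaces. In~\cite{FLOR25}, the summands on one side of a Seifert circle all veer in the same direction, and all surfaces are oriented. We have to give up both properties, so we replace the monodromy by a local comparison.

Cap off a state circle by one disk above and one disk below the projection sphere. A decomposition sphere meets the two disks in two systems of chords with the same endpoints. At each endpoint we record to which side the upper chord veers from the lower one. If the two systems differ at a point of the link, we find a chord whose two ends veer in opposite ways. Every such chord gives rise to another one, and no chord is ever repeated. This is absurd, so the two systems agree at that point, and a decomposition circle can be read off.

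Several ingredients have precedents. Cutting a disk along the second half of a Murasugi sphere goes back to Gabai~\cite{Gab}, and was done for non-orientable surfaces by Ozawa~\cite{Oza11}. That a product disk falls into product disks in this way is the content of~\cite[Lemma~3.1]{FLOR25}. The idea of comparing two systems of chords comes from~\cite{FLOR24}. Our disks $Q_A$ are a variant of the disks along non-prime arcs in~\cite{FKP13}, and Lemma~\ref{lem:words} is a version of the classical fact that reduced alternating diagrams have essential checkerboard surfaces~\cite{Aum}. The new steps are the computation of the veering in Lemma~\ref{lem:bubble} and its propagation in Proposition~\ref{prop:veer}.

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes a model for state surfaces and associates words with paths in their complements. In Section~\ref{sec:normal}, we put a decomposition sphere in normal position and cut it into bigons. Section~\ref{sec:veer} contains the veering argument, from which we deduce the main theorem in Section~\ref{sec:main}. The counterexamples are constructed in Section~\ref{sec:counter}.

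\section{Preliminaries on state surfaces and words}\label{sec:prelim}

\subsection{Homogeneously adequate diagrams}
Let $D\subset S^2\subset S^3$ be a connected diagram of a link~$L$. A \emph{state} $\sigma$ assigns a sign to each crossing, where $+$ stands for the $A$-smoothing and $-$ for the $B$-smoothing. Performing these smoothings turns $D$ into disjoint \emph{state circles}. Each crossing leaves behind a \emph{segment} $e$ that joins the two smoothed strands and carries the sign~$\sigma(e)$. The \emph{state graph} $G_\sigma$ has the state circles as vertices and the segments as edges. A \emph{block} of a graph is a maximal connected subgraph that has at least one edge and no cut vertex of its own.

\begin{definition}
The diagram $D$ is \emph{homogeneously adequate} if there is a state $\sigma$ such that $G_\sigma$ has no loops and $\sigma$ is constant on each block of~$G_\sigma$.
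\end{definition}

\begin{example}
If $\sigma$ is the Seifert state of an oriented diagram, then $G_\sigma$ is bipartite, and the condition says that $D$ is \emph{homogeneous}. Such a diagram is \emph{alternative} if, in addition, any two blocks in the same component of the complement of the Seifert circles have the same sign. If $\sigma$ is constant, the condition says that $D$ is \emph{$A$-adequate} or \emph{$B$-adequate}. A diagram is \emph{semi-adequate} if it has one of these two properties, and \emph{adequate} if it has both.
\end{example}

A \emph{decomposition sphere} for a non-split link $L$ is a sphere that meets $L$ transversely in two points, such that neither of the balls it bounds meets $L$ in just an unknotted arc. We call $L$ \emph{prime} if there is no such sphere; thus the unknot counts as prime. A \emph{decomposition circle} for $D$ is a circle in $S^2$ that meets $D$ transversely in two points away from the crossings and has crossings on both sides. We call $D$ \emph{prime} if there is no such circle. As in~\cite{FLOR25}, a decomposition circle is \emph{honest} if capping it off above and below $S^2$ yields a decomposition sphere.

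We use the following result.

\begin{theorem}[{\cite[Theorem~2.15]{Oza11}}]\label{thm:ozawa}
A connected homogeneously adequate diagram without nugatory crossings represents a non-split link. If the diagram has a crossing, then this link is not the unknot.
\end{theorem}

From here until the end of Section~\ref{sec:veer}, the diagram $D$ is connected, has no nugatory crossings, and is homogeneously adequate by virtue of a fixed state~$\sigma$.

\subsection{Caps, gates, and sectors}
Write $B^+$ and $B^-$ for the two balls bounded by~$S^2$. Choose disjoint properly embedded disks $P_C^+\subset B^+$ bounded by the state circles~$C$, and let $P_C^-\subset B^-$ be their reflections. We call $P_C^\ell$ the \emph{cap} of $C$ at \emph{level} $\ell\in\{+,-\}$. Signs are identified with $\pm1$ throughout.

Thicken each segment $e$ to a half-twisted \emph{band}, whose handedness is determined by~$\sigma(e)$. The band is attached to the state circles along two short closed arcs, its \emph{gates}. It meets the caps only in its gates, and it meets $S^2$ only in its gates and in its core~$e$. All gates are disjoint. The union $\Sigma$ of the bands and the lower caps is the \emph{state surface}, and $L=\partial\Sigma$.

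A \emph{region} $R$ is the closure of a component of the complement of the state circles in~$S^2$. The spheres $P_C^+\cup P_C^-$ cut $S^3$ into manifolds $M_R$ with $M_R\cap S^2=R$, and each $M_R\cap B^\pm$ is a ball. The gates of the segments in $R$ are called \emph{$R$-gates}. A state circle borders two regions, and each gate on it belongs to exactly one of them.

Collapsing the complementary disks of $R$ to points turns the segments in $R$ into a plane graph~$G_R$. We view its faces as subsets of $R$ and call them the \emph{faces of~$R$}. A point $z\in\partial R$ that is not on an $R$-gate lies on the boundary of a unique face~$f_R(z)$.

Since every state circle separates $S^2$, the graphs $G_R$ are connected, and their blocks are exactly the blocks of~$G_\sigma$. A bridge of $G_R$ would be a nugatory crossing. Hence each block has at least two edges at each of its vertices, and each face of a block is bounded by a cycle.

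Let $X$ be a block of $G_R$ and let $C$ be a vertex of~$X$. The gates of $X$ cut $C$ into at least two open arcs, the \emph{$X$-sectors} on~$C$. Every component of $G_R\setminus X$ is attached to $X$ at a single vertex, within a single sector. By going around everything that is attached within a sector~$A$, we find an arc $\nu_A\subset R$ that avoids the segments and joins two points of $A$ close to the two ends of~$A$. We choose these arcs to be disjoint as $A$ ranges over the $X$-sectors on all vertices of~$X$.

Let $f_A$ be the face of $R$ that contains~$\nu_A$. It is adjacent to the segments at both ends of~$A$. Different $X$-sectors on $C$ lie in different faces of~$X$, so
\begin{equation}\label{eq:distinct}
f_A\neq f_{A'}\quad\text{for distinct $X$-sectors $A$ and $A'$ on the same circle.}
\end{equation}

\subsection{Words}
Let $W_R$ be the group generated by the faces $f$ of $R$, subject only to the relations $f^2=1$. Each element is represented by a unique \emph{reduced} word, that is, one in which consecutive letters are different. Consider a path in $M_R$ that avoids the bands and is transverse to~$S^2$. Its \emph{word} is the product of the faces it crosses. As an element of $W_R$, the word is invariant under homotopies that avoid the bands and fix the endpoints.

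Suppose a path runs alongside the band of $e$ from one gate to the other, staying on one side of the band. If it starts in $B^\ell$, then it ends in $B^{-\ell}$, and it crosses $S^2$ once on the way. For a suitable orientation of $S^2$, it does so in the face to the right of $e$ if $\ell\sigma(e)=+$, and in the face to the left of $e$ otherwise. We call this face the \emph{letter} of $e$ when traversed starting at level~$\ell$.

Accordingly, a \emph{walk} $\omega$ in $G_R$ is an edge path together with an initial level, and the level changes along each edge. Its word $w(\omega)\in W_R$ is the product of its letters. A walk is \emph{reduced} if no edge is immediately retraced. Deleting a retraced edge does not change the word. A closed walk is not required to return to its initial level.

Orient the state circles arbitrarily, so that we may speak of the directions $+$ and $-$ along them. Homogeneity enters the proof through the following observation. Since $\sigma$ is constant on a block $X$, for each vertex $C$ of $X$ there is a sign $d_C(X)$ with this property:
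\begin{equation}\label{eq:letter}
\parbox{0.82\linewidth}{an edge of $X$ that leaves $C$ at level $\ell$, or arrives at $C$ at level~$\ell$, has the letter $f_A$, where $A$ is the $X$-sector that follows its gate in the direction $\ell\, d_C(X)$.}
\end{equation}

\begin{lemma}\label{lem:words}
Let $\omega$ be a reduced walk in $G_R$.
\begin{enumerate}[(a)]
\item If $\omega$ lies in one block, then its letters form a reduced word.
\item If $\omega$ is non-empty and starts and ends at the same vertex $C$, then $w(\omega)$ is neither $1$ nor a face incident to~$C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two consecutive edges of $\omega$ use different gates on the circle between them. So (a) follows from \eqref{eq:letter} and~\eqref{eq:distinct}.

Statement (b) only involves a signed plane graph. We prove it for all connected unions $G$ of blocks of $G_R$, by induction on the number of blocks. For a single block it follows from~(a), because $\omega$ has at least two edges.

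If there are several blocks, then some face $f$ of $G$ meets some vertex $u$ twice. A circle that passes through $u$ and otherwise lies in $f$ divides $G$ into two smaller connected unions of blocks $G_1$ and $G_2$. The only face adjacent to both is~$f$. Hence the group of $G$ is the amalgamated product $W_1*_{\langle f\rangle}W_2$ of the groups of $G_1$ and~$G_2$. By induction, a non-empty reduced closed walk in $G_i$ based at $u$ has its word in $W_i\setminus\langle f\rangle$. By the normal form theorem for amalgamated products \cite[Chapter~IV.2]{LS}, a product of two or more such words, taken alternately from $G_1$ and $G_2$, lies in neither $W_1$ nor~$W_2$.

If $\omega$ lies in $G_1$ or in $G_2$, the induction hypothesis applies. So suppose that it uses edges of both. If $C=u$, then $w(\omega)$ is an alternating product as above, so it is neither $1$ nor a face. Otherwise, say $C\in G_1\setminus G_2$. Then $\omega=\omega_0\eta\omega_1$, where $\omega_0$ and $\omega_1$ lie in $G_1$, and $\eta$ is an alternating product of closed walks at $u$ whose first and last factors lie in~$G_2$. Thus $w(\eta)\notin W_1$, and so $w(\omega)\notin W_1$. But all faces incident to $C$ belong to~$W_1$.
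\end{proof}

In particular, no closed walk based at $C$, reduced or not, has a face incident to $C$ as its word.

\section{Decomposition spheres in normal position}\label{sec:normal}

In this section and the next, we assume that $L$ has a decomposition sphere.

\subsection{Chords}
Fix a cocore in each band, that is, an arc across the band with both ends on~$L$. The \emph{weight} of a decomposition sphere in general position is its number of intersections with the cocores. We may stretch a thin neighborhood of each cocore over its band. Without changing the weight, this arranges that the sphere meets each band in arcs that run from gate to gate, parallel to the core. We also make the sphere transverse to the state circles and the caps.

Among such spheres of minimal weight, choose a sphere $S$ whose intersection with the caps has the fewest closed curves. The two points $p$ and $q$ of $S\cap L$ lie on state circles, away from the gates. The arcs of $S\cap P_C^\ell$ are called the \emph{chords} on $C$ at level~$\ell$.

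\begin{lemma}\label{lem:normal}
The intersection of $S$ with the caps contains no closed curves. For every chord on a circle $C$, each of the two arcs of $C$ between its ends contains at least two endpoints of gates. In particular, no chord has both ends on the same gate.
\end{lemma}

\begin{proof}
Suppose there is a closed curve, and surger $S$ along the disk bounded by an innermost one. No sphere meets $L$ transversely in exactly one point, so one of the two resulting spheres is disjoint from~$L$. By Theorem~\ref{thm:ozawa}, it bounds a ball disjoint from~$L$. The other one is therefore a decomposition sphere. It has fewer closed curves and its weight is no larger, a contradiction.

Now suppose that a chord cuts off an arc $I\subset C$ that contains at most one endpoint of a gate. Passing to an outermost such chord, we may assume that the chord and $I$ bound a disk $\Delta$ in the cap that meets $S$ only in the chord. There are three cases.

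If $I$ lies in a gate, extend $\Delta$ into the band up to the cocore. Pushing $S$ across the extended disk reduces the weight by two. If $I$ contains one endpoint of a gate, then the chord joins $p$ or $q$ to that gate. Again extend $\Delta$ up to the cocore. Pushing $S$ across this disk slides $p$ or $q$ along $L$ and reduces the weight by one. Finally, if $I\subset L$, then $I$ joins $p$ to~$q$, and $\Delta$ shows that $I$ is an unknotted arc in one of the balls bounded by~$S$. Any other components of $L$ in that ball are disjoint from $\Delta$ and could be split off, so there are none. Then $S$ is not a decomposition sphere.
\end{proof}

\subsection{Pieces}
Let $\Gamma\subset S$ be the graph formed by the chords and by the arcs in the bands. Its vertices are the points of $S$ on the state circles. At each vertex one upper and one lower chord end. At every vertex other than $p$ and $q$, an arc in a band ends as well.

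We call the components of $S\setminus\Gamma$ \emph{pieces}, and those contained in $M_R$ \emph{$R$-pieces}. A chord on $C$ borders exactly one $R$-piece for each of the two regions $R$ adjacent to~$C$.

Follow the boundary of an $R$-piece along a chord until it reaches a vertex~$z$. If $z$ is on an $R$-gate, the boundary continues through the band, and then along a chord at the opposite level. If $z$ is not on an $R$-gate, the boundary turns into the other chord at~$z$. In that case we call $z$ a \emph{corner} of the piece.

By Lemma~\ref{lem:normal}, any part of the boundary without corners follows a reduced walk in~$G_R$. If we push the boundary slightly into the piece, we can read off its word: the bands contribute their letters, and a corner $z$ contributes~$f_R(z)$.

\begin{lemma}\label{lem:bigons}
Every piece is a disk with exactly two corners.
\end{lemma}

\begin{proof}
Suppose a piece is a disk. Then the word of its boundary is trivial. If there were no corner, the boundary would follow a non-empty reduced closed walk with word~$1$. If there were a single corner $z$, it would follow a closed walk with word $f_R(z)$, based at the circle that contains~$z$. Lemma~\ref{lem:words}(b) excludes both. So a piece that is a disk has at least two corners.

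The points $p$ and $q$ lie in the same component of $\Gamma$, because they form the boundary of the compact $1$-manifold $S\cap\Sigma$. Let $\Gamma_0$ be a component of $\Gamma$ with $v$ trivalent vertices. By Euler's formula, $S\setminus\Gamma_0$ consists of $2+v/2$ disks. Each trivalent vertex accounts for one corner, and each of $p$ and $q$ accounts for two.

If $\Gamma$ were disconnected, we could take an innermost component $\Gamma_0$ not containing~$p$. All but one of its complementary disks would be pieces, and counting corners would give $v\geq 2(1+v/2)$. So $\Gamma$ is connected. Then the pieces are $2+v/2$ disks with $v+4$ corners in total, and each has exactly two.
\end{proof}

The two corners divide the boundary of a piece into two \emph{sides}. We orient both sides from the same corner to the other one. They start at opposite levels.

\subsection{Cutting pieces along a block}
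Fix a block $X$ of $G_R$. For each $X$-sector $A$, we take the endpoints of $\nu_A$ so close to the ends of $A$ that all gates and all vertices of $\Gamma$ in $A$ lie between them. Join these endpoints by arcs $\beta_A^+$ and $\beta_A^-$ in the two caps. We choose the arcs so that different sectors have disjoint arcs, and so that a chord at level $\ell$ crosses $\beta_A^\ell$ once if exactly one of its ends lies in~$A$, and not at all otherwise.

The curves $\nu_A\cup\beta_A^\pm$ bound disks in the balls $M_R\cap B^\pm$. Gluing these along $\nu_A$, we obtain disjoint disks $Q_A\subset M_R$ that avoid the bands and satisfy
\[
\partial Q_A=\beta_A^+\cup\beta_A^-,\qquad Q_A\cap S^2=\nu_A.
\]
We take them to be transverse to~$S$. A path in $Q_A$ from $\beta_A^+$ to $\beta_A^-$ has the word~$f_A$, while a path with both ends on the same one of these arcs has the word~$1$. Closed curves of $S\cap Q_A$ play no role below.

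\begin{lemma}\label{lem:cut}
Let $A$ be an $X$-sector on a circle $C$.
\begin{enumerate}[(a)]
\item For every $R$-piece $E$, each arc of $E\cap Q_A$ joins $\beta_A^+$ to $\beta_A^-$ and separates the two corners of~$E$.
\item Let $y$ be a vertex on a gate at one end of $A$. If both chords that start at $y$ end in $A$, then the points where they cross $\partial Q_A$ are joined by an arc of $S\cap Q_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An arc $\lambda$ of $E\cap Q_A$ cuts $E$ into two disks, each with trivial boundary word. Suppose first that both ends of $\lambda$ lie on~$\beta_A^\ell$, so that $\lambda$ has the word~$1$. If each of the two disks contains one corner, then either of them gives a closed walk with word $f_R(z)$, based at the circle of its corner~$z$. This contradicts Lemma~\ref{lem:words}(b). So one of the disks contains no corner. The part of $\partial E$ in that disk follows a reduced closed walk with word~$1$, which must be empty. Then both ends of $\lambda$ lie on the same chord, contrary to the choice of~$\beta_A^\ell$.

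Thus $\lambda$ joins $\beta_A^+$ to $\beta_A^-$. If it cut off a disk without corners, we would obtain a closed walk at $C$ with word~$f_A$. This again contradicts Lemma~\ref{lem:words}(b).

(b) Let $g$ be the gate containing $y$, and let $t$ be the endpoint of $\nu_A$ next to~$g$. Say that $y$ is the $r$-th vertex on $g$, counted from~$t$. Fix a level~$\ell$. The chord at $y$ cuts off an arc of $C$ that contains $t$ and lies in $g\cup A$. The chords starting at the $r-1$ earlier vertices of $g$ end in this arc. By Lemma~\ref{lem:normal}, they end in~$A$. They are therefore exactly the chords that cross $\beta_A^\ell$ between $t$ and the chord at~$y$.

So at both levels, the chord at $y$ is the $r$-th one to cross~$\beta_A^\ell$. By~(a), the disjoint arcs of $S\cap Q_A$ join the $r$-th crossing on $\beta_A^+$ to the $r$-th crossing on~$\beta_A^-$.
\end{proof}

We use Lemma~\ref{lem:cut}(a) in the following form. The two sides of an $R$-piece cross $\bigcup_A\partial Q_A$ equally often, where $A$ ranges over all $X$-sectors. For each $j$, the $j$-th crossings of the two sides are at opposite levels, and they are joined by an arc in one of the~$Q_A$.

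A \emph{run} of a side in $X$ is a maximal non-empty sequence of consecutive edges of $X$ in its walk. The chord before a run and the chord after it each join a gate of $X$ to an $X$-sector. So each of them crosses $\bigcup_A\partial Q_A$ exactly once. The chords within a run do not cross it.

\section{Veering of chords}\label{sec:veer}

Throughout this section, we fix a state circle $C$ and write $d(X)$ for $d_C(X)$. For a vertex $y$ on $C$, let $y^\ell$ denote the other end of the chord at level $\ell$ that starts at~$y$.

\begin{definition}
Suppose $y^+\neq y^-$. The \emph{veering} $\tau(y)\in\{+,-\}$ is the direction in which one has to travel along $C$, starting from $y$, in order to meet $y^+$ before~$y^-$. If $y^+=y^-$, then $\tau(y)$ is not defined.
\end{definition}

For either level $\ell$, it follows that
\begin{equation}\label{eq:tau}
\tau(y)=s\quad\Longleftrightarrow\quad\text{$y^\ell$ is met before $y^{-\ell}$ in the direction $\ell s$.}
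\end{equation}

\subsection{Pieces with a chord as a side}
Let $R$ be a region adjacent to~$C$. Let $\gamma$ be a chord on $C$, at level $-\ell$ say, whose ends $x$ and $x'$ are not on $R$-gates. Then $x$ and $x'$ are the two corners of the $R$-piece $E$ that borders~$\gamma$, and $\gamma$ is one side of~$E$. We describe the other side; see Figure~\ref{fig:bubble}.

\begin{lemma}\label{lem:bubble}
The other side of $E$, oriented from $x$ to $x'$, has the form
\[
\delta_0\,\omega_1\,\delta_1\cdots\omega_k\,\delta_k
\]
for some $k\geq0$. Here each $\delta_i$ is a chord on $C$ at level~$\ell$. Each $\omega_i$ follows a walk of length two in a block $X_i$ of $G_R$, from a vertex $y_i$ on $C$ to a vertex $y_i'$ on~$C$.

If $k=0$, then $f_R(x)=f_R(x')$. If $k\geq1$, then the veering is defined at the ends of all the $\delta_i$, and
\begin{align}
\tau(y_i)&=\tau(y_i')=d(X_i)\quad\text{for } 1\leq i\leq k,\label{eq:inner}\\
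\tau(x)&=-d(X_1),\qquad\tau(x')=-d(X_k).\label{eq:outer}
\end{align}
\end{lemma}

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[->] (-0.8,0)--(8.4,0) node[right]{$C$};
\foreach \t in {0,3,4.5,7.5} {\draw[line width=2.5pt] (\t-0.3,0)--(\t+0.3,0);}
\foreach \t in {0,3,6} {\draw (\t,0) arc (180:0:0.75);}
\node at (0.75,1) {$\delta_0$};
\node at (3.75,1) {$\delta_1$};
\node at (6.75,1) {$\delta_2$};
\draw (1.5,0) to[bend right=50] node[below]{$\gamma$} (6,0);
\fill (1.5,0) circle (1.5pt);
\fill (6,0) circle (1.5pt);
\node at (0,-0.35) {$y_1$};
\node at (1.35,-0.35) {$x$};
\node at (3,-0.35) {$y_1'$};
\node at (4.5,-0.35) {$y_2$};
\node at (6.2,-0.3) {$x'$};
\node at (7.5,-0.35) {$y_2'$};
\end{tikzpicture}
\caption{The chords on $C$ in the boundary of $E$, for $\ell=+$, $k=2$, $d(X_1)=+$, and $d(X_2)=-$. Gates are drawn thick. The two ends of $\gamma$ veer oppositely, and so do the two ends of~$\delta_1$.}
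\label{fig:bubble}
\end{figure}

\begin{proof}
Let $X$ be a block in which the other side has a run, and consider the disks $Q_A$ for~$X$. The chord $\gamma$ crosses $\bigcup_A\partial Q_A$ at most twice, and each run accounts for two crossings of the other side. By Lemma~\ref{lem:cut}(a), there is exactly one run $\omega$ in~$X$, and $\gamma$ has two crossings. So $C$ is a vertex of $X$, and $x$ and $x'$ lie in different $X$-sectors $A$ and~$A'$. Moreover, the chord before $\omega$ crosses $\beta_A^\ell$ and the chord after $\omega$ crosses~$\beta_{A'}^\ell$. These two crossings are joined to the crossings of $\gamma$ by arcs in $Q_A$ and~$Q_{A'}$.

The part of $E$ between these two arcs shows that $w(\omega)=f_Af_{A'}$. By Lemma~\ref{lem:words}(a), the run has length two, and its letters are $f_A$ and~$f_{A'}$. It starts and ends on $C$ at level~$\ell$. As this holds for every block that occurs, the side has the stated form. If $k=0$, then the boundary word of $E$ is $f_R(x)f_R(x')$, so these two faces agree.

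Now let $X=X_i$, and let $g$ be the gate that contains~$y_i$. The first letter of $\omega_i$ is~$f_A$. By \eqref{eq:letter} and \eqref{eq:distinct}, the sector $A$ follows $g$ in the direction $\ell\,d(X_i)$. The chord $\delta_{i-1}$ crosses $\beta_A^\ell$, so $y_i^\ell\in A$.

We claim that $y_i^{-\ell}\notin A$. Otherwise, by Lemma~\ref{lem:cut}(b), an arc in $Q_A$ would join $\delta_{i-1}$ to the other chord at~$y_i$. But the arc in $Q_A$ that starts on $\delta_{i-1}$ ends on~$\gamma$. The other chord at $y_i$ would thus be~$\gamma$, which has no end on an $R$-gate. This proves the claim.

By Lemma~\ref{lem:normal}, we also have $y_i^{-\ell}\notin g$. Traveling from $y_i$ in the direction $\ell\,d(X_i)$, we therefore meet $y_i^\ell$ before~$y_i^{-\ell}$. By~\eqref{eq:tau}, $\tau(y_i)=d(X_i)$. The same argument applies to $y_i'$, with $A'$ and $\delta_i$ in place of $A$ and~$\delta_{i-1}$. This proves~\eqref{eq:inner}.

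Finally, take $i=1$. We have $x\in A$ and $x^\ell=y_1\in g$, whereas $x^{-\ell}=x'$ lies outside $A\cup g$. Traveling from $x$ in the direction $-\ell\,d(X_1)$, we pass through $A$ into $g$, and so we meet $x^\ell$ first. Hence $\tau(x)=-d(X_1)$. The computation at $x'$ is symmetric.
\end{proof}

\subsection{There is no veering at a point of the link}

\begin{proposition}\label{prop:veer}
The two chords that start at $p$ have the same other end.
\end{proposition}

\begin{proof}
Let $C$ be the state circle that contains $p$, and assume $p^+\neq p^-$. Call a chord on $C$ \emph{mixed} if the veering is defined at both of its ends and takes different values there. We construct an infinite sequence of distinct mixed chords.

Let $R_0$ be a region adjacent to $C$ such that $p^-$ is not on an $R_0$-gate. Let $R_0,R_1,R_2,\dots$ alternate between the two regions adjacent to~$C$. Apply Lemma~\ref{lem:bubble} to the lower chord at $p$ and the region~$R_0$. Since $p^+\neq p^-$, we have $k\geq1$. Set $\gamma_1=\delta_0$. This chord joins $p$ to $y_1$, and it is mixed because $\tau(p)=-d(X_1)$ and $\tau(y_1)=d(X_1)$. Neither of its ends is on an $R_1$-gate.

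Suppose that $\gamma_n$ is a mixed chord with no end on an $R_n$-gate. Apply Lemma~\ref{lem:bubble} to $\gamma_n$ and~$R_n$, and let $E_n$ be the piece in question. As the veering is defined at the ends of $\gamma_n$, we have $k\geq1$. By~\eqref{eq:outer}, $d(X_1)\neq d(X_k)$. Hence $d(X_i)\neq d(X_{i+1})$ for some $1\leq i<k$. Set $\gamma_{n+1}=\delta_i$. This chord joins $y_i'$ to $y_{i+1}$, so it is mixed by~\eqref{eq:inner}. Both of its ends are on $R_n$-gates, and hence neither is on an $R_{n+1}$-gate.

For $n\geq1$, we can recover $\gamma_n$ from $\gamma_{n+1}$. Indeed, the gates at the ends of $\gamma_{n+1}$ determine~$R_n$. The piece $E_n$ is the only $R_n$-piece that borders~$\gamma_{n+1}$. And $\gamma_n$ is the only side of $E_n$ that consists of a single chord.

Consequently, any repetition in the sequence would lead to $\gamma_1=\gamma_j$ for some $j\geq2$. This is impossible, since $\gamma_1$ ends at $p$ while $\gamma_j$ has both ends on gates. So the $\gamma_n$ are distinct. But there are only finitely many chords.
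\end{proof}

\begin{remark}
For alternative diagrams and for semi-adequate diagrams, $d(X)$ depends only on the side of $C$ on which $X$ lies. In those cases the existence of $\gamma_1$ already contradicts~\eqref{eq:outer}. The iteration is needed when blocks of both signs share a region, as they may in a homogeneous diagram.
\end{remark}

\section{Homogeneously adequate links are visually prime}\label{sec:main}

We can now state our main theorem precisely.

\begin{theorem}\label{thm:main}
Let $L$ be a link with a connected homogeneously adequate diagram~$D$. Then $L$ is prime unless $D$ has an honest decomposition circle.
\end{theorem}

We need one elementary observation, both for the proof and for the corollaries. Cutting $D$ along a decomposition circle and closing up the two halves gives connected diagrams $D_1$ and $D_2$ with fewer crossings. The decomposition circle meets exactly one state circle, and $G_\sigma$ is the one-point union of the state graphs of $D_1$ and $D_2$ at this vertex. Hence $D_1$ and $D_2$ are homogeneously adequate by virtue of the restrictions of~$\sigma$. Note that the Seifert state restricts to the Seifert state, and a constant state restricts to a constant state.

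\begin{corollary}\label{cor:iff}
A connected homogeneously adequate diagram without nugatory crossings is prime if and only if its link is prime.
\end{corollary}

\begin{proof}
If the diagram is prime, apply Theorem~\ref{thm:main}. If it is not, then $D_1$ and $D_2$ have crossings but no nugatory ones. By Theorem~\ref{thm:ozawa}, neither represents the unknot.
\end{proof}

For $A$-adequate diagrams, this solves \cite[Problem~10.6]{FKP13}; the easier implication is \cite[Corollary~3.21]{FKP13}.

\begin{corollary}\label{cor:factors}
Let $L$ be a non-split link that is homogeneous, $A$-adequate, $B$-adequate, adequate, or homogeneously adequate. Then every prime factor of $L$ has the same property. If $L$ is adequate, its crossing number is the sum of the crossing numbers of its prime factors.
\end{corollary}

\begin{proof}
Take a diagram with the given property and cut it along decomposition circles for as long as possible. The resulting diagrams inherit the property, and they represent prime links by Theorem~\ref{thm:main}. By uniqueness of the prime decomposition~\cite{Has}, the non-trivial ones among these links are the prime factors of~$L$. The last statement follows because adequate diagrams realize the crossing number~\cite{Thi}.
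\end{proof}

The main case of Theorem~\ref{thm:main} is the following.

\begin{proposition}\label{prop:prime}
A connected, prime, homogeneously adequate diagram represents a prime link.
\end{proposition}

\begin{proof}
A connected diagram with at most one crossing represents the unknot. So we may assume that $D$ has at least two crossings. Being prime, it then has no nugatory crossings. Suppose that $L$ has a decomposition sphere, and choose $S$ as in Section~\ref{sec:normal}.

Let $C$ be the state circle that contains~$p$. By Proposition~\ref{prop:veer}, both chords at $p$ end at the same vertex~$x$. Let $R$ and $R'$ be the two regions adjacent to $C$, labeled so that $x$ is not on an $R$-gate. Lemma~\ref{lem:bubble} applies to a chord at $p$ and the region $R$, with $k=0$. It gives
\begin{equation}\label{eq:face}
f_R(p)=f_R(x).
\end{equation}

Primeness of $D$ is used in the following way. Let $t\neq p$ be a point of $C$ outside the gates with $f_R(p)=f_R(t)$ and $f_{R'}(p)=f_{R'}(t)$. Joining $p$ to $t$ through these two faces gives a circle that meets $D$ only in $p$ and~$t$. One side of this circle contains no crossings. So one of the two arcs of $C$ between $p$ and $t$ contains no gates.

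\smallskip\noindent\emph{Case 1: $x=q$.}
Then \eqref{eq:face} holds for $R'$ as well, and we may take $t=q$. The resulting arc without gates contradicts Lemma~\ref{lem:normal}.

\smallskip\noindent\emph{Case 2: $x$ lies on a gate $g$ of a block $X$ of $G_{R'}$.}
Let $A$ be the $X$-sector that contains~$p$, and let $E$ be the $R'$-piece with a corner at~$p$. Both sides of $E$ begin with a chord from $p$ to $x$, which crosses~$\partial Q_A$. They continue with runs $\omega^+$ and $\omega^-$ in $X$, which start with the same edge but at opposite levels. By Lemma~\ref{lem:cut}(a), the first crossings of the two sides are joined by an arc in~$Q_A$. The second crossings, which come directly after the runs, are joined by an arc in some~$Q_{A'}$. These two arcs cut $E$ into three disks, and the first two of them yield
\[
f_{R'}(p)=f_A\qquad\text{and}\qquad w(\omega^+)=f_A\,w(\omega^-)\,f_{A'}.
\]

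By Lemma~\ref{lem:words}(a), the letters of $\omega^+$ and of $\omega^-$ form reduced words. Suppose that $f_A$ is not the first letter of~$\omega^-$. Then $f_A\,w(\omega^-)$ is a reduced word of length at least two. So the reduced form of $f_A\,w(\omega^-)\,f_{A'}$ begins with $f_A$, and $f_A$ is the first letter of~$\omega^+$. In either case $f_A$ is a letter of the edge at~$g$. By \eqref{eq:letter} and \eqref{eq:distinct}, the sector $A$ is adjacent to~$g$.

Let $t$ be the endpoint of $\nu_A$ next to~$g$. Then $f_{R'}(t)=f_A=f_{R'}(p)$. There is no $R$-gate between $t$ and $x$, so \eqref{eq:face} gives $f_R(t)=f_R(x)=f_R(p)$. Hence one of the arcs of $C$ between $p$ and $t$ contains no gates. Extending this arc from $t$ to $x$, we obtain an arc between the two ends of a chord that contains only one endpoint of a gate. This contradicts Lemma~\ref{lem:normal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
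We argue by induction on the number of crossings. Suppose that $L$ is not prime. By Proposition~\ref{prop:prime}, $D$ has a decomposition circle. If it is honest, we are done.

Otherwise, one of the two diagrams it produces, say $D_2$, represents the unknot. Then $D_1$ is a homogeneously adequate diagram of $L$ with fewer crossings, so it has an honest decomposition circle. We may choose this circle to avoid the small disk in which $D$ differs from~$D_1$. Inside that disk, both diagrams show an unknotted arc. The circle is therefore an honest decomposition circle for $D$ as well.
\end{proof}

\section{Cromwell's conjecture fails for fibered knots}\label{sec:counter}

In this section, we describe a diagram by its signed Tait graph. This is the plane graph with a vertex for each black region of a checkerboard coloring and an edge for each crossing. The diagram is prime if this graph has no loops and no cut vertices. If the graph is bipartite, then the black surface is orientable, and it is the result of Seifert's algorithm for the induced orientation.

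We recall the Reidemeister moves of types II and III in this language. A move of type II deletes two edges of opposite sign that bound a face, or contracts two edges of opposite sign that meet at a bivalent vertex. A move of type III replaces a trivalent vertex whose three edges do not all have the same sign by a triangular face, or conversely. Each side of the triangle receives the negative of the sign of the edge opposite to it.

For odd $k\geq1$, let $D_k$ be the diagram whose Tait graph $G_k$ is shown in Figure~\ref{fig:graph}. The vertex $u$ is joined to $a$ by a positive edge, to $m$ by a negative edge, and to $b$ by $k$ negative edges. The vertex $v$ is joined to $b$ by a negative edge, to $m$ by a positive edge, and to $a$ by $k$ positive edges. In addition, there is a path of two positive edges from $a$ to $m$, and a path of two negative edges from $m$ to~$b$.

Let $K_k$ be the closure of the $3$-braid $\sigma_1^k\sigma_2^{-1}\sigma_1\sigma_2^{-1}$. For example, $K_1=4_1$ and $K_3=6_2$.

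\begin{figure}[ht]
\centering
\begin{tikzpicture}[dot/.style={circle,fill,inner sep=1.5pt}]
\node[dot,label=left:$a$] (a) at (-2.4,0) {};
\node[dot,label=above right:$m$] (m) at (0,0) {};
\node[dot,label=right:$b$] (b) at (2.4,0) {};
\node[dot,label=above:$u$] (u) at (0,1.5) {};
\node[dot,label=below:$v$] (v) at (0,-1.5) {};
\node[dot] (c) at (-1.2,0) {};
\node[dot] (d) at (1.2,0) {};
\draw (u)--(a)--(c)--(m)--(v);
\draw[dashed] (u)--(m)--(d)--(b)--(v);
\foreach \t in {0,15,30} {
\draw[dashed] (u) to[bend left=\t] (b);
\draw (v) to[bend left=\t] (a);}
\end{tikzpicture}
\caption{The graph $G_k$ for $k=3$. Positive edges are solid and negative edges are dashed.}
\label{fig:graph}
\end{figure}

\begin{proposition}\label{prop:counter}
For odd $k\geq1$, the diagram $D_k$ is prime and represents the connected sum of $K_k$ with its mirror image. This knot is fibered, and Seifert's algorithm applied to $D_k$ yields its fiber surface. For $k\geq3$, every Reidemeister move on $D_k$ increases the number of crossings.
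\end{proposition}

\begin{proof}
The graph $G_k$ has no loops and no cut vertices, so $D_k$ is prime.

To identify the knot, consider a vertex whose edges are a positive edge to $x$, a negative edge to $y$, and $k\geq1$ parallel negative edges to~$z$. We claim that Reidemeister moves replace this vertex and its edges by a positive edge $xz$, a negative edge $yz$, and a path of $k$ positive edges from $x$ to~$y$.

For $k=1$, this is a move of type~III. For $k>1$, use a move of type II to split the vertex into two vertices $u_1$ and $u_2$, joined to a new vertex $x'$ by a negative and a positive edge, respectively. Let $u_1$ keep the edge to $x$ and the neighboring edge to~$z$, and let $u_2$ keep the other edges. A move of type III at $u_1$ produces positive edges $xz$ and $xx'$ and a negative edge~$x'z$. By induction, $u_2$ can be replaced by a positive edge $x'z$, a negative edge $yz$, and a path of $k-1$ positive edges from $x'$ to~$y$. The two edges $x'z$ cancel, and the claim follows.

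Apply the claim at $u$ with $(x,y,z)=(a,m,b)$. Apply it with all signs reversed at $v$ with $(x,y,z)=(b,m,a)$. This creates two edges $ab$ of opposite sign, which bound the outer face and cancel. What remains are three positive paths of lengths $k$, $2$, and $1$ from $a$ to $m$, and three negative paths of the same lengths from $m$ to~$b$. A graph made of three such paths is a Tait graph of the alternating closed braid diagram of $K_k$ or of its mirror image. This identifies the knot.

The braid that defines $K_k$ is homogeneous, so $K_k$ is fibered of genus $(k+1)/2$ by~\cite{Sta}. The connected sum is thus fibered of genus $k+1$. The graph $G_k$ is bipartite, with $7$ vertices and $2k+8$ edges. So Seifert's algorithm yields a surface of Euler characteristic $-2k-1$, that is, of genus $k+1$. A minimal genus Seifert surface of a fibered knot is its fiber surface.

Finally, let $k\geq3$. Then $G_k$ has no vertices of valence one or three, and all of its faces have even length. Hence $D_k$ has no monogons and no triangles. The two edges of $G_k$ at any bivalent vertex, or around any face of length two, have the same sign. So there is no move of type III, and no move of type I or II that removes crossings.
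\end{proof}

\begin{remark}\label{rem:sharp}
Neither half of the hypothesis of Theorem~\ref{thm:main} can be dropped. Adequacy is needed because a constant state is constant on blocks for every diagram.

As for homogeneity, take the Tait graph that consists of three paths of length two between two vertices, with five positive edges and one negative edge. It is bipartite and has no cut vertex. So it is the Seifert graph of a prime diagram, which differs from a special alternating diagram by one crossing change. Contracting the path that contains the negative edge is a move of type~II. This shows that the link is a connected sum of two Hopf links. The Seifert surface is a pair of pants, so it has minimal genus.
\end{remark}

\begin{thebibliography}{FLOR25}

\bibitem[Aum56]{Aum}
R.~J. Aumann, \emph{Asphericity of alternating knots}, Ann. of Math. (2) \textbf{64} (1956), 374--392.

\bibitem[Cro89]{Cro89}
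P.~R. Cromwell, \emph{Homogeneous links}, J. London Math. Soc. (2) \textbf{39} (1989), 535--552.

\bibitem[Cro93]{Cro93}
P.~R. Cromwell, \emph{Positive braids are visually prime}, Proc. London Math. Soc. (3) \textbf{67} (1993), 384--424.

\bibitem[FKP13]{FKP13}
D.~Futer, E.~Kalfagianni, and J.~S. Purcell, \emph{Guts of surfaces and the colored Jones polynomial}, Lecture Notes in Math. 2069, Springer, 2013. arXiv:1108.3370.

\bibitem[FKP15]{FKP15}
D.~Futer, E.~Kalfagianni, and J.~S. Purcell, \emph{Hyperbolic semi-adequate links}, Comm. Anal. Geom. \textbf{23} (2015), 993--1030. arXiv:1311.3008.

\bibitem[FLOR24]{FLOR24}
P.~Feller, L.~Lewark, and M.~Orbegozo Rodriguez, \emph{Homogeneous braids are visually prime}, arXiv:2408.15730.

\bibitem[FLOR25]{FLOR25}
P.~Feller, L.~Lewark, and M.~Orbegozo Rodriguez, \emph{Monodromies of surfaces in 3-manifolds, right-veeringness, and primeness of links}, arXiv:2509.09615.

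\bibitem[Gab83]{Gab}
D.~Gabai, \emph{The Murasugi sum is a natural geometric operation}, Contemp. Math. \textbf{20} (1983), 131--143.

\bibitem[Has58]{Has}
Y.~Hashizume, \emph{On the uniqueness of the decomposition of a link}, Osaka Math. J. \textbf{10} (1958), 283--300.

\bibitem[LS77]{LS}
R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[LT88]{LT}
W.~B.~R. Lickorish and M.~B. Thistlethwaite, \emph{Some links with non-trivial polynomials and their crossing-numbers}, Comment. Math. Helv. \textbf{63} (1988), 527--539.

\bibitem[Men84]{Men}
W.~Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology \textbf{23} (1984), 37--44.

\bibitem[Oza02]{Oza02}
M.~Ozawa, \emph{Closed incompressible surfaces in the complements of positive knots}, Comment. Math. Helv. \textbf{77} (2002), 235--243.

\bibitem[Oza11]{Oza11}
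M.~Ozawa, \emph{Essential state surfaces for knots and links}, J. Aust. Math. Soc. \textbf{91} (2011), 391--404. Numbering as in arXiv:math/0609166.

\bibitem[Sta78]{Sta}
J.~R. Stallings, \emph{Constructions of fibred knots and links}, Proc. Sympos. Pure Math. \textbf{32}, Part 2 (1978), 55--60.

\bibitem[Sto08]{Sto}
A.~Stoimenow, \emph{Knots of (canonical) genus two}, Fund. Math. \textbf{200} (2008), 1--67. Numbering as in arXiv:math/0303012.

\bibitem[Thi88]{Thi}
M.~B. Thistlethwaite, \emph{On the Kauffman polynomial of an adequate link}, Invent. Math. \textbf{93} (1988), 285--296.

\end{thebibliography}

\end{document}
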